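\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\IP}{\mathbf P}
\newcommand{\n}{\mathbf n}
\newcommand{\Ann}{\mathcal A}
\newcommand{\co}[2]{\langle\sigma_{#1}\sigma_{#2}\rangle}
\newcommand{\lr}{\leftrightarrow}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\wt}{wt}

\title[The boundary exponent of finite-range Ising models]{The boundary exponent of two-dimensional Ising models with finite-range interactions}
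\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a critical ferromagnetic Ising model on $\Z^2$ with symmetric finite-range couplings that include the nearest-neighbour ones. We show that in the half-plane with free boundary conditions, two boundary spins at distance $n$ satisfy
\[
n^{-1-o(1)}\le\co0n\le C/n .
\]
The boundary spin therefore has exponent $1/2$, as in the exactly solvable planar model. No planarity, reflection positivity or smallness of the additional couplings is assumed. The proof compares the effect of displacing the boundary with the $2\times2$ minors of the matrix of boundary correlations.
\end{abstract}

\maketitle

\section{Introduction}

The critical exponents of the nearest-neighbour Ising model on $\Z^2$ are known from its exact solution. In particular, McCoy and Wu~\cite{MW} found that correlations along a free boundary decay like the inverse of the distance. Universality predicts the same exponents for every ferromagnetic interaction of finite range. When bonds cross, however, there is no exact solution. The prediction has been confirmed for sufficiently weak perturbations of the solvable model, for the energy in~\cite{GGM}, for boundary spins by Cava, Giuliani and Greenblatt~\cite{CGG}, and for bulk spins in the recent preprint~\cite{OAI}.

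On planar graphs, boundary correlations have a rigid algebraic structure. They are Pfaffians of the two-point function~\cite{GBK}. Lis~\cite{Lis} proved that the two-point functions between two boundary arcs form a totally nonnegative matrix, and expressed its minors through double random currents. Galashin and Pylyavskyy~\cite{GP} then characterised all planar boundary correlation matrices by inequalities of this kind. Aizenman, Duminil-Copin, Tassion and Warzel~\cite{ADTW} showed that the Pfaffian relations reappear at large distances in every critical finite-range model. Their theorem leaves the two-point function itself undetermined.

In this article we determine its exponent for all such models with positive nearest-neighbour coupling. The idea is as follows. Suppose that $\co0n$ decays like $n^{-\alpha}$. Take two boundary points at scale $r$ and two at scale $R\gg r$. By the Pfaffian relation, the covariance of the two pairs is one of the $2\times2$ minors of~\cite{Lis}. After normalisation it has order $(r/R)^{1+\alpha}$, the extra power coming from cancellation in the determinant. We show that this covariance controls the effect at distance $R$ of \emph{any} change of the couplings in a boundary box of size $r$. On the other hand, moving the boundary by a distance $R$ has an effect of order one, and takes $(R/r)^2$ such changes. Hence $1+\alpha\le2$. The opposite inequality holds because, on any graph, the covariance is at least the minor.

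This is a lattice version of the principle that the operator displacing a boundary has dimension two~\cite{BC}. To carry it out we need crossing estimates for a non-planar random-cluster model, where an open path does not act as a wired boundary and the planar arguments of~\cite{DHN,DT} do not apply. We derive them from the switching lemma for two currents on different graphs~\cite{GHS,ADS}. Gluing crossing paths by local modifications goes back to~\cite{DST,NTW} for percolation on slabs and to~\cite{ADTW} for currents. Our implementation uses random even subgraphs, in the spirit of~\cite{GJ}. The quantity by which we measure influence is a variant of the mixing rate of Duminil-Copin and Manolescu~\cite{DM}.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:tools} collects the tools, Section~\ref{sec:cross} contains the crossing estimates, and Section~\ref{sec:infl} studies influence across a half-annulus. The main results are proved in Section~\ref{sec:proofs}.

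\section{Main results}\label{sec:results}

Let $J:\Z^2\setminus\{0\}\to[0,\infty)$ be finitely supported and invariant under the symmetries of the square, with $J(1,0)>0$. Join $u,v\in\Z^2$ by an edge $e$ when $J(u-v)>0$, and give it the coupling $J_e=\beta_cJ(u-v)$. Here $\beta_c$ is the threshold for spontaneous magnetisation on $\Z^2$. We identify a subset of $\Z^2$ with the graph it induces. For a finite graph $G$, let $\langle\cdot\rangle_G$ be the expectation for the measure on $\{\pm1\}^G$ proportional to
\[
\prod_{e=\{u,v\}}\exp(J_e\sigma_u\sigma_v).
\]
For infinite $G$ we take the limit along finite subgraphs.

Let $\HH=\Z\times\Z_{\ge0}$, and write $x$ for the boundary point $(x,0)$. Put
\[
K(n)=\co0n_\HH .
\]

\begin{theorem}[Universality of the boundary exponent]\label{thm:main}
There is $C<\infty$, and for every $\varepsilon>0$ there is $c_\varepsilon>0$, such that
\[
c_\varepsilon n^{-1-\varepsilon}\le K(n)\le Cn^{-1}\qquad\text{for all }n\ge1.
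\]
\end{theorem}

\begin{example}
The theorem covers the square lattice with nearest-neighbour coupling $J_1>0$ and coupling $J_2$ on both diagonals of each face, for every ratio $J_2/J_1\ge0$. It also covers the spread-out models of any finite range.
\end{example}

Let $\Lambda_n=[-n,n]^2$ and $B_n=\Lambda_n\cap\HH$. Let $\pi(n)$ be the expectation of $\sigma_0$ in $\HH$ when all spins outside $B_n$ are fixed to $+1$. It is also the boundary one-arm probability of the random-cluster model.

\begin{theorem}\label{thm:arm}
We have $cK(n)\le\pi(n)^2\le CK(n)$. In particular $\pi(n)=n^{-1/2+o(1)}$.
\end{theorem}

Apart from classical facts, the only input is the following result.

\begin{theorem}[{\cite{ADTW}}]\label{thm:adtw}
For fixed $k$ and boundary points $x_1<\dots<x_{2k}$,
\[
\langle\sigma_{x_1}\cdots\sigma_{x_{2k}}\rangle_\HH=(1+o(1))\Pf\big[K(x_j-x_i)\big]_{i<j}
\qquad\text{as }\min_i(x_{i+1}-x_i)\to\infty .
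\]
\end{theorem}

It follows that the free fermion is the only possible scaling limit.

\begin{corollary}\label{cor:limit}
For real $x_1<\dots<x_{2k}$, the correlation $S_n=\langle\prod_i\sigma_{\lfloor nx_i\rfloor}\rangle_\HH$ equals $n^{-k+o(1)}$. If $K(\lfloor tn\rfloor)/K(n)$ converges for every $t>0$, then
\[
\lim_{n\to\infty}K(n)^{-k}S_n=\Pf\Big[\frac1{x_j-x_i}\Big]_{i<j}.
\]
\end{corollary}

\begin{remark}
We do not prove that these ratios converge, and we do not remove the $\varepsilon$ from Theorem~\ref{thm:main}. Theorems~\ref{thm:main} and~\ref{thm:arm} are unconditional.
\end{remark}

\section{Random currents and random clusters}\label{sec:tools}

Constants $c,C$ depend on $J$ and on the parameters named in each statement. Distances are in the maximum norm, and $\ell$ is the range of $J$. Sizes of domains are large compared with $\ell$ and are rounded to integers. We use the Griffiths inequalities without comment. In particular, correlations increase when edges are added or a set of vertices is contracted to one vertex.

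Two paths \emph{meet} if they are joined by a nearest-neighbour path of bounded length. In all our domains, vertices at bounded distance are joined by such a path. Hence two paths meet whenever they intersect when drawn with straight edges. For example, paths joining interlaced pairs of points on, or within bounded distance of, the boundary of a simply connected domain always meet.

\subsection*{Currents}
A current on $G$ is a function $\n$ from edges to $\Z_{\ge0}$, with weight $\prod_eJ_e^{\n_e}/\n_e!$. Its sources are the vertices incident to an odd number of \emph{odd edges}, that is, edges with $\n_e$ odd. For $G\subset G'$, let $\IP^{S,S'}_{G',G}$ be the law of independent currents $\n$ on $G'$ and $\n'$ on $G$, sampled proportionally to their weights, with sources $S$ and $S'$. The switching lemma~\cite{GHS,ADS} says that for $p,q\in G$ the quantity
\[
\langle\sigma_S\rangle_{G'}\langle\sigma_{S'}\rangle_G\,\IP^{S,S'}_{G',G}(p\lr q\text{ by edges of $G$ with }\n+\n'>0)
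\]
is unchanged when $S,S'$ are replaced by $S\triangle\{p,q\},S'\triangle\{p,q\}$. Here $\sigma_S=\prod_{v\in S}\sigma_v$.

\begin{lemma}\label{lem:switch}
Let $\mathcal M$ be the event that $p$ and $q$ can be joined in $G$ using odd edges of $\n$ or $\n'$ and at most $k$ other nearest-neighbour edges. Then
\[
\langle\sigma_S\rangle_{G'}\langle\sigma_{S'}\rangle_G\,\IP^{S,S'}_{G',G}(\mathcal M)\le C_k\langle\sigma_S\sigma_p\sigma_q\rangle_{G'}\langle\sigma_{S'}\sigma_p\sigma_q\rangle_G .
\]
\end{lemma}

\begin{proof}
Given the odd edges of both currents, the remaining edges of $\n'$ are independently nonzero with probability $1-1/\cosh J_e$. On $\mathcal M$, the connection required by the switching lemma therefore has conditional probability at least $c^k$.
\end{proof}

We call this \emph{switching $p$ and $q$}. For points $1,2,3,4$ in cyclic order on the boundary of a rectangle, a strip or a cross, it gives
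\begin{equation}\label{eq:inter}
\co13\co24\le C\min\big(\co12\co34,\ \co14\co23\big).
\end{equation}
On any graph, the switching lemma shows that the four-point function equals the sum over the three pairings, minus twice any one of them times a probability~\cite{Aiz}. This gives the Lebowitz inequality, and also
\begin{equation}\label{eq:minor}
\langle\sigma_u\sigma_v\sigma_a\sigma_b\rangle-\co uv\co ab\ge\big|\co ua\co vb-\co ub\co va\big| .
\end{equation}

We record three more standard facts. First, if $G'$ is obtained from $G$ by adding one vertex $g$, then
\begin{equation}\label{eq:ghost}
\co xy_{G'}-\co xy_G\le\co xg_{G'}\co yg_{G'}.
\end{equation}
Indeed, the left side is $\co xy_{G'}\IP^{\{x,y\},\emptyset}_{G',G}(x\not\lr y\text{ in }G)$. On this event $\n$ connects $x$ to $g$, and the right side is $\co xy_{G'}\IP^{\{x,y\},\emptyset}_{G',G'}(x\lr g)$.

Second, divide the edges at a vertex $g$ into groups, and let $G_i$ be the graph keeping only the $i$th group. The GHS inequality~\cite{GHS} makes the magnetisation subadditive in the external field, so
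\begin{equation}\label{eq:sub}
\co vg_G\le\sum_i\co vg_{G_i}.
\end{equation}

Third, for a current on $G$ with sources $x,y$, call the component of $x$ in the odd edges the \emph{source cluster}. It contains $y$. Let $\wt_G(\mathcal C)$ be $\co xy_G$ times the probability that it equals $\mathcal C$. Then
\begin{equation}\label{eq:restr}
\wt_{G'}(\mathcal C)\le\wt_G(\mathcal C)\qquad\text{for }\mathcal C\subset G\subset G'.
\end{equation}
To see this, let $E$ be the set of edges of $G$ touching $\mathcal C$. By the high-temperature expansion,
\[
\wt_G(\mathcal C)=\prod_{e\in\mathcal C}\tanh J_e\Big/\Big\langle\prod_{e\in E}(1+\sigma_e\tanh J_e)\Big\rangle_{G\setminus E},
\]
and the denominator increases with $G$. All these statements pass to infinite strips, where clusters are finite and correlations decay exponentially.

\subsection*{Random clusters}
Let $\phi_G$ be the random-cluster measure with $q=2$ and $p_e=1-e^{-2J_e}$, so that $\co xy_G=\phi_G(x\lr y)$. We use its Markov property, its monotonicity and the FKG inequality, which also hold after conditioning on some edges; see~\cite{Gri}.

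Suppose that near $x$ the graph lies in a horizontal or vertical half-plane with $x$ on its boundary. Given the edges farther than $n$ from $x$, the probability that $x$ is connected beyond distance $n$ is at most $\pi(n)$. We call the use of this bound \emph{removing an arm}. For instance, $K(3n)\le\pi(n)^2$.

Let $S$ be a finite set of edges and $U,V$ disjoint sets of vertices. A \emph{witness} for the event $\{U\lr V\text{ in }S\}$ is a set $\eta$ of open edges of $S$, chosen uniformly among those with even degree at every vertex outside $U\cup V$. It is \emph{successful} if its degrees on $U$ have odd sum. A successful witness contains a path from $U$ to $V$. If the event occurs, the witness is successful with probability $1/2$, since success is then a nonzero linear condition.

\begin{lemma}\label{lem:witness}
Let $\omega$ have a random-cluster law, possibly conditioned on the states of some frozen edges. Given $\omega$, choose independent witnesses for a family of events, with each edge lying in at most $k$ of the sets $S$. Given all witnesses and all other edges, a non-frozen nearest-neighbour edge is open with probability at least $c_k>0$. Hence, if $\Gamma$ is a set of at most $m$ such edges determined by the witnesses, then
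\[
\mathbf E\,Z(\omega\cup\Gamma)\le c_k^{-m}\,\mathbf E\,Z(\omega)\qquad\text{for every }Z\ge0.
\]
\end{lemma}

\begin{proof}
An admissible witness is chosen with probability $2^{-d}$, where $d$ is the dimension of the space of admissible sets. Opening an edge keeps the witness admissible and raises $d$ by at most one. So the conditional odds that $e$ is open are at least $2^{-k-1}p_e/(1-p_e)$. The last claim follows by opening the edges of $\Gamma$ one at a time.
\end{proof}

Together with FKG this gives the following rule, which we call \emph{gluing}. Suppose that any paths realising the connection events $E_1,\dots,E_k$ meet so as to link $p$ to $q$. Then $\phi(p\lr q)\ge c_k\prod_i\phi(E_i)$.

Criticality enters through the next lemma.

\begin{lemma}\label{lem:crit}
\textup{(a)} Contract $\Lambda_n$ to a vertex $w$ and the complement of $\Lambda_{2n}$ to a vertex $g$. Then $\co wg\ge c$.

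\textup{(b)} For $p>0$ and $T>1$ there is $N$ such that, whenever $n\ge NL$, the $\phi_{[-Tn,Tn]\times[0,L]}$-probability that $[-n,n]\times[0,L]$ is crossed horizontally is less than $p$.
\end{lemma}

\begin{proof}
(a) Otherwise the annulus is crossed with small probability under all boundary conditions, at $\beta_c$ and hence at a slightly larger $\beta$. Counting chains of disjoint annuli shows that there is no infinite cluster at this $\beta$, a contradiction.

(b) Otherwise the probability is at least $p/2$ for some $\beta\in(\beta_c/2,\beta_c)$. We produce an infinite cluster at this $\beta$. To the edge from $z$ to $z+(n,0)$ of $n\Z^2$ associate the \emph{bundle} of rectangles
\[
z+[-n/2,3n/2]\times[2iL,(2i+1)L],\qquad0\le i<M=\lfloor n/4L\rfloor,
\]
and treat vertical edges symmetrically. Call two bundles adjacent if their edges are perpendicular and share an endpoint. This makes the bundles a square lattice, and each rectangle of a bundle traverses each rectangle of an adjacent one.

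Choose a witness for the lengthwise crossing of every rectangle, and fix a crossing path in each successful witness. A bundle is \emph{rich} if at least $pM/8$ of its witnesses are successful. For bundles at mutual distance at least $CTn$, the successes dominate independent trials of probability $p/4$.

Given the witnesses, Lemma~\ref{lem:witness} shows that the nearest-neighbour edges dominate Bernoulli percolation with a fixed parameter. For two adjacent rich bundles, the short connections between their paths thus dominate a random bipartite graph with a fixed edge probability. This graph is connected with probability tending to one as $M\to\infty$.

Call a bundle bad if it is not rich, or if this graph is disconnected for some rich neighbour. Any $m$ bundles are all bad with probability at most $\delta^m$, where $\delta\to0$ as $M\to\infty$. The Peierls argument gives an infinite path of bundles that are not bad, and hence an infinite cluster.
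\end{proof}

\section{Crossing estimates}\label{sec:cross}

Let $\Sigma_L=\Z\times[0,L]$ and $K_L(n)=\co0n_{\Sigma_L}$. Applying~\eqref{eq:inter} to $0,m,n,n+m$ and to $0,n-m,n,n+m$ gives, for $m<n$,
\begin{equation}\label{eq:chain}
K_L(n)\le CK_L(m),\qquad K_L(n+m)\,K_L(m)\ge c\,K_L(n)\,K_L(2m).
\end{equation}
We first show that where correlations decay, they are carried by clusters of bounded size.

\begin{lemma}\label{lem:local}
Let $w\ge4n$ and $D=[-w,w]\times[0,\min(L,16w)]$. Then
\[
\co{-n}n_D\ge K_L(2n)-CK_L(w/2).
\]
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the source cluster of a current on $\Sigma_L$ with sources $\pm n$. By~\eqref{eq:restr} it suffices to show that $K_L(2n)\IP(\mathcal C\not\subset D)\le CK_L(w/2)$.

Let $p$ be the probability that $\mathcal C$ reaches the vertical line through $w$. On this event, choose a path $\gamma\subset\mathcal C$ from a source to that line whose maximal height $h$ is least. Let $\mathcal C'$ be an independent copy of $\mathcal C$ translated by $w$. Comparing the values of $h$ for the two copies, we see that with probability at least $p^2/2$ the path $\gamma$ exists and $\mathcal C'$ reaches height $h$.

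In that case $\gamma$ and its mirror image in the line form an arch over the sources of $\mathcal C'$, which $\mathcal C'$ must intersect. The law of $\mathcal C'$ is symmetric about the line. So $\mathcal C$ and $\mathcal C'$ meet with probability at least $p^2/4$. Lemma~\ref{lem:switch} and~\eqref{eq:chain} give $p^2K_L(2n)^2\le CK_L(w/2)^2$.

Now suppose $L>16w$. Let $q$ be the probability that $\mathcal C$ stays between abscissas $\pm w$ and exceeds height $16w$. In the square $Q=[0,L]^2$, take independent currents with sources $(2w\pm n,0)$ and $(0,6w\pm n)$. A cluster of the above shape for the first current meets every transposed cluster of this shape for the second. By~\eqref{eq:restr} and Lemma~\ref{lem:switch}, there are sources $u$ of the first and $v$ of the second with $\co uv_Q\ge cqK_L(2n)$.

Let $\bar u,\bar v$ be their reflections in the diagonal. The pairs $\{u,v\}$ and $\{\bar u,\bar v\}$ interlace. So~\eqref{eq:inter} gives $\co uv_Q\le C\co u{\bar v}_Q\le CK_L(w/2)$.
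\end{proof}

\begin{lemma}\label{lem:strip}
Suppose that $K_L(n)\le AK_L(2n)$. With constants depending on $A$,
\[
n\le CL,\qquad\pi(CL)^2\le CK_L(n),\qquad K_L(w)\le C\frac LwK_L(n)\quad(w\ge n).
\]
Suppose also that $n\ge L/A$. For every $T$ there are $T'$ and $c_T>0$ such that, in $D=[-T'L,T'L]\times[0,L]$, we have $\co{-t}t_D\ge c_TK_L(n)$ for $t\le TL$, and $[-TL,TL]\times[0,L]$ is crossed horizontally with $\phi_D$-probability at least $c_T$.
\end{lemma}

\begin{proof}
Choose $m\in\{2n,4n,8n,\dots\}$ maximising $mK_L(m)$. Then $K_L(m/2)\le CK_L(m)$. By~\eqref{eq:chain}, $K_L(jm)\ge c_jK_L(m)$ for all $j\ge1$, and $K_L(w)\le C(m/w)K_L(m)$ for $w\ge m$. So by Lemma~\ref{lem:local} there are rectangles $D_j=[-T_jm,T_jm]\times[0,L]$ with
\begin{equation}\label{eq:Dj}
\co{-jm}{jm}_{D_j}\ge c_jK_L(m).
\end{equation}

Let $G=D_3$, and let $G'$ be $\HH$ with $\HH\setminus G$ contracted to $g$. Give $\n$ the sources $\pm m$ and $\n'$ the sources $\pm3m$. An odd path of $\n$ between its sources either stays in $G$, or consists of two paths to $g$. In the second case both of them meet an odd path of $\n'$ between $\pm3m$. Switching $-m$ and $m$, and using the Lebowitz inequality, we get
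\[
\co{-m}m_{G'}\co{-3m}{3m}_G\le C\langle\sigma_{-3m}\sigma_{-m}\sigma_m\sigma_{3m}\rangle_G\le CK_L(m)^2 .
\]
Put $s=T_3+1$. Let $\theta$ be the expectation of $\sigma_0$ when the spins of $\HH$ outside $[-sm,sm]\times[0,L]$ are $+1$. Then $\theta^2\le\co{-m}m_{G'}\le CK_L(m)$.

Now use~\eqref{eq:Dj} with $j=3s$, and remove two arms of conditional probability at most $\theta$. This shows that $[-sm,sm]\times[0,L]$ is crossed with $\phi_{D_j}$-probability at least $c$. By Lemma~\ref{lem:crit}(b), $m\le CL$. Hence $\pi(CL)\le\theta$, and the first three claims follow.

If $n\ge L/A$, then~\eqref{eq:chain} gives $K_L(2t)\ge c_TK_L(n)$, and Lemma~\ref{lem:local} transfers this bound to $D$. The crossing estimate follows by taking a larger $t$ and removing two arms of length $CL$.
\end{proof}

For $L$ a power of two, put $k(L)=K_L(L/64)$. Lemma~\ref{lem:local} gives
\[
K_L(L/128)\le k(L/2)+Ck(L).
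\]
So if $k(L/2)\le Ak(L)$, all of Lemma~\ref{lem:strip} applies with $n=L/128$. One such scale prevents fast decay at all larger scales.

\begin{lemma}\label{lem:floor}
If $k(r/2)\le Ak(r)$, then $k(R)\ge c(r/R)^8k(r)$ for all powers of two $R\ge Cr$, with constants depending on $A$.
\end{lemma}

\begin{proof}
Put $\kappa=k(r)^{1/2}$, and fix $T\ge4$ with $\pi(Tr/2)\le C\kappa$.

\emph{Two small contracted sets.} Start from Lemma~\ref{lem:crit}(a) with $n=3R$. Divide the edges at $w$ into $O(R/r)$ groups, each leading into an $r\times r$ block of $\Lambda_{3R}$. By~\eqref{eq:sub}, one block alone has correlation at least $cr/R$ with $g$.

This block is the corner of a square of side $2R$ inside $\Lambda_{3R}$. Choose coordinates in which the block, still called $w$, is $[-r,-1]^2$, and the square is $[-2R,-1]^2$. Restoring the part of the old $\Lambda_{3R}$ outside this square, and then contracting all vertices outside the new $\Lambda_R$, only increases the correlation.

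Apply~\eqref{eq:sub} again, at the outer vertex. We obtain a vertex $w'$, attached within distance $\ell$ of a segment of length $r$ on a side of $\Lambda_R$, with
\[
\co w{w'}\ge c(r/R)^2.
\]
By symmetry this side is vertical. The bound persists when the graph, apart from $w$ and $w'$, is enlarged to the simply connected domain
\[
D=\big([-R,R]\times[-2R,2R]\big)\setminus\{(x,y):-R/2<x<0,\ y<0\}.
\]

\emph{Replacing them by points.} Let $a=(-Tr,0)$ and $b=(0,-Tr)$. For a large constant $T'$, consider the cross
\[
X=\big([-T'r,T'r]\times[0,r]\big)\cup\big([0,r]\times[-T'r,T'r]\big)\subset D.
\]
By Lemma~\ref{lem:strip}, both $\co a{-a}_X$ and $\co b{-b}_X$ are at least $c\kappa^2$. Removing two arms gives $\co{-a}{-b}_X\le C\kappa^2$. So~\eqref{eq:inter} yields $\co ab_D\ge c\kappa^2$.

Let $\n$ live on $D\cup\{w,w'\}$ with sources $w,w'$, and $\n'$ on $D\cup\{w'\}$ with sources $a,b$. An odd path from $a$ to $b$ either visits $w'$ or meets the odd path from $w$ to $w'$. Switch $a$ and $w'$. Since $\co aw\le C\kappa$, we get $\co b{w'}_{D\cup\{w'\}}\ge c\kappa(r/R)^2$.

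Next let $x,x'$ be the points of the vertical side at distance $Tr$ above and below the segment carrying $w'$. Then $\co x{x'}_D\ge c\kappa^2$ and $\co x{w'}\le C\kappa$. A path from $x$ to $x'$ in $D$ meets every path from $w'$ to $b$. Switching $x$ and $b$ gives $\co b{x'}_D\ge c\kappa^2(r/R)^2$.

Remove the arm at $b$, and fill in the missing part of the rectangle. We find that in $[-R,R]\times[-2R,2R]$ there is a point $x'=(\pm R,t)$, with $|t|\le3R/2$, such that
\begin{equation}\label{eq:seed}
\phi(x'\lr\Lambda_{2Tr})\ge c\kappa(r/R)^2,\qquad\phi(x'+\Lambda_{2Tr}\lr\Lambda_{2Tr})\ge c(r/R)^2.
\end{equation}
The second bound comes from removing the arm at $x'$ as well.

\emph{Gluing.} Work in $\Sigma_{2R}$, and call a translate of $\Lambda_{2Tr}$ a box. A rotated copy of the first event in~\eqref{eq:seed} joins a boundary point $u$ to the box at $(0,R)$. Its translate joins $u+R$ to the box at $(R,R)$. The second event at scale $R/2$ and its mirror image join these two boxes to a common box at $(R/2,y)$, where $R/4\le y\le7R/4$.

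By Lemma~\ref{lem:strip}, each of the three boxes is surrounded with probability at least $c$ by lengthwise crossings of four rectangles of width $r$. Gluing these sixteen events gives $K_{2R}(R)\ge c\kappa^2(r/R)^8$. Finally $k(2R)\ge cK_{2R}(R)$ by~\eqref{eq:chain}.
\end{proof}

\begin{proposition}\label{prop:rsw}
We have $\pi(2n)\ge c\pi(n)$ and $cK(n)\le\pi(n)^2\le CK(n)$. For every $L$, the conclusions of Lemma~\ref{lem:strip} hold with $n=L$ and with $\pi(L)^2$ in place of $K_L(n)$. Moreover, for every $\delta>0$ there is $T$ such that
\begin{equation}\label{eq:flat}
K_L(n)\le\delta\,\pi(n)^2\qquad\text{for }n\ge TL.
\end{equation}
\end{proposition}

\begin{proof}
Call $r$ regular if $k(r/2)\le2^9k(r)$. If no scale in $(r,R]$ is regular, then $k(R)\le(r/R)^9k(r)$. Lemma~\ref{lem:floor}, applied to a fixed $r$ with a suitable $A$, shows that large regular scales exist. Applied with $A=2^9$, it shows that consecutive regular scales have bounded ratio.

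Given $L$, choose a regular $r\le L$ comparable to $L$ and small enough that $\pi(L)^2\le Ck(r)$. Then, for every fixed $T\ge1$,
\[
c_T\pi(L)^2\le K_r(TL)\le K_L(TL)\le K(TL)\le\pi(TL/3)^2 .
\]
This proves the first two claims, and shows that $K_L(L)$ and $K_L(2L)$ are comparable to $\pi(L)^2$. Finally, if $K_L(n)>\delta\pi(n)^2$, then Lemma~\ref{lem:strip} applies to $\lfloor n/2\rfloor$ with $A=C/\delta$, and bounds $n/L$.
\end{proof}

Let $\In(r)$ be the set of edges with both endpoints in $B_r$, and $\Out(R)$ the set of those with no endpoint in $B_R$. The remaining edges form the \emph{annulus} $\Ann(r,R)$. It is \emph{crossed} if an open path joins $B_r$ to $\HH\setminus B_R$.

\begin{lemma}\label{lem:corridor}
\textup{(a)} Two points on opposite sides of $\Sigma_L$ at distance at most $TL$ have correlation at least $c_T\pi(L)^2$.

\textup{(b)} There are constants $s\ge3$ and $s'\ge2s$ such that $\co{-sr}{sr}_{B_{s'r}\setminus B_r}\ge c\pi(r)^2$.

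\textup{(c)} In any subgraph of $\HH$, and under any boundary conditions on the two sides of $\Ann(r,R)$, this annulus is crossed with probability at most $C\pi(R)/\pi(r)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rsw}, the points $\pm n$ have correlation at least $c_0\pi(n)^2$ in a rectangle $[-T'n,T'n]\times[0,n]$. Let $n$ be so large a multiple of $L$ that $K_L(2n)\le c_0\pi(n)^2/2$. Contract the part of the rectangle above height $L$ to a vertex $g$. By~\eqref{eq:ghost} and symmetry, $\co ng\ge c\pi(L)$.

Lengthen the lower part to a rectangle $D$ of height $L$ and length $O(L)$ in which $a=(-2T'n,L)$ and $b=(2T'n,L)$ have correlation at least $c\pi(L)^2$. A path from $n$ to $g$ meets every path in $D$ from $a$ to $b$. Switching $n$ and $a$, and using $\co ag\le\pi(L)$, gives $\co nb_D\ge c\pi(L)^2$. Removing the arm at $b$, we get
\begin{equation}\label{eq:tall}
\phi_D(n\text{ is connected to height }2L/3)\ge c\pi(L).
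\end{equation}

For (a), glue two copies of this event, one from each side, to a long horizontal crossing of the middle third of the strip. For (b), take $L=4r$ and do the same with two copies based at $\pm sr$.

For (c) we may assume $R\ge2s'r$. Let $G'$ be $\HH$ with $B_r$ contracted to $w$ and $\HH\setminus B_R$ to $g$, and let $G=G'\setminus\{w\}$. A path between $\pm sr$ in $G$ either visits $g$ or meets every path from $w$ to $g$. Switching $sr$ and $g$ gives
\[
\co wg_{G'}\co{-sr}{sr}_G\le C\co w{sr}_{G'}\co{-sr}g_G\le C\pi(r)\pi(R).
\]
Now use (b). Identifying $w$ with $g$ changes probabilities by a factor of at most two, and gives the largest boundary condition.
\end{proof}

We call a translate of the region in (b) a \emph{corridor}, and the two marked points its \emph{feet}. Fix $\delta>0$. By removing arms, one foot is connected in the corridor to the $\delta r$-neighbourhood of the other with probability at least $c_\delta\pi(r)$. The two neighbourhoods are connected with probability at least $c_\delta$. Both bounds hold whatever the configuration outside the corridor.

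\section{Influence across a half-annulus}\label{sec:infl}

Let $\mathcal G_r$ be the set of subgraphs of $\HH$ that contain $\HH+(0,r)$ and all vertical nearest-neighbour edges. These graphs arise when the boundary is moved by $r$, piece by piece. The vertical edges keep them connected and, on their own, do not affect correlations. All radii below are at least $2r$. We tacitly intersect $G\in\mathcal G_r$ with a box whose size is sent to infinity at the end, and write $\phi=\phi_G$.

Call an annulus \emph{thick} if the bound in Lemma~\ref{lem:corridor}(c) is at most $1/2$. Call it \emph{wide} if it contains three concentric thick annuli with disjoint edge sets.

\begin{lemma}\label{lem:mix}
\textup{(a)} Let $Z\ge0$ be a monotone function of the edges on one side of a thick annulus. Its conditional expectations given the edges on the other side differ by a factor of at most two.

\textup{(b)} Let $t,t'$ be the spin configurations on the two sides of a wide annulus. Whatever the couplings on these sides, their joint law satisfies $\mu(t,t')\le C\mu(t)\mu(t')$.
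\end{lemma}

\begin{proof}
(a) The extreme conditional laws are $\phi^1$ and $\phi^0$, where the other side is all open or all closed. Let $D$ be the event that the annulus is not crossed. On $D$, revealing the clusters of the other side leaves a free measure dominated by $\phi^0$. For increasing $Z$ this gives $\frac12\phi^1(Z)\le\phi^1(Z1_D)\le\phi^0(Z)$. For decreasing $Z$ it gives $\phi^1(Z1_D)\ge\frac12\phi^0(Z)$.

(b) Let $\tilde\phi$ be the random-cluster measure on the annulus with each side contracted. Up to a constant and a factor of at most two, the partition function of the annulus given $t,t'$ is $\tilde\phi(N)$. Here $N$ is the event that no open path joins two boundary vertices of opposite spins.

We may take the first and third thick annuli adjacent to the two sides. Let $N_t$ be the event that no open path in the first joins opposite spins of $t$. Define $N_{t'}$ likewise in the third. Then $N\subset N_t\cap N_{t'}$, with equality when neither of these two annuli is crossed. By FKG and by (a) for the middle annulus,
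\[
\tfrac14\tilde\phi(N_t)\tilde\phi(N_{t'})\le\tilde\phi(N)\le2\tilde\phi(N_t)\tilde\phi(N_{t'}).
\]
So $\mu(t,t')$ is a product up to bounded factors, which proves the claim.
\end{proof}

Let $p_{ij}$ be the probability that all edges of $\In(\rho)$ have state $i$ and all edges of $\Out(R)$ have state $j$, where $1$ means open and $0$ closed. Define the \emph{influence} $\psi=\psi_G(\rho,R)$ by
\begin{equation}\label{eq:psi}
1+\psi=\frac{p_{11}p_{00}}{p_{10}p_{01}}=\frac{\mu(S\cap S')}{\mu(S)\mu(S')}.
\end{equation}
In the last expression $\mu$ is the Ising measure with edge set $\Ann(\rho,R)$, while $S$ and $S'$ are the events that $\sigma$ is constant on $B_\rho$ and off $B_R$. Thus $\psi$ depends only on the annulus. It is at most $C$ if the annulus is wide.

For an increasing function $g$, put
\[
\osc_\rho(g)=\phi(g\mid\In(\rho)\text{ open})-\phi(g\mid\In(\rho)\text{ closed}),
\]
and define $\osc^R(g)$ in the same way with $\Out(R)$. By the FKG lattice condition, the ratio of the two extreme conditional laws of the edges on one side is increasing. So it varies by exactly the factor $1+\psi$. It follows that $\psi$ decreases when the annulus is enlarged. It also follows that $\osc_\rho(g)\le\psi\,\phi(g)$ for increasing $g\ge0$ depending on $\Out(R)$.

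Consider the increasing function
\[
f=\frac{1_{\In(\rho)\text{ open}}}{\phi(\In(\rho)\text{ open})}-\frac{1_{\In(\rho)\text{ closed}}}{\phi(\In(\rho)\text{ closed})}.
\]
The same observation, together with $(1-u)+(1-v)\ge1-uv$ for $u,v\in[0,1]$, gives
\begin{equation}\label{eq:f}
\frac\psi{1+\psi}\le\osc^R(f)\le2\psi,\qquad\Cov(f,g)=\osc_\rho(g).
\end{equation}

\begin{lemma}\label{lem:submult}
If $\rho<s<s'<R$ and $\Ann(s+\ell,s'-\ell)$ is wide, then
\[
\psi(\rho,R)\le C\,\psi(\rho,s)\,\psi(s',R).
\]
\end{lemma}

\begin{proof}
In the notation of~\eqref{eq:psi}, let $t$ and $t'$ be the spins on $B_{s+\ell}\setminus B_s$ and on $B_{s'}\setminus B_{s'-\ell}$. Put $a(t)=\mu(S\mid t)$ and $b(t')=\mu(S'\mid t')$. The indicators of $S$ and $S'$ are positive combinations of products of spins. By Ginibre's inequality~\cite{Gin}, $a$ and $b$ therefore take their maxima $a^*,b^*$ at the all-plus configurations.

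By the Griffiths inequality, $a^*\le(1+\psi(\rho,s))\mu(a)$, and similarly for $b$. The Markov property and Lemma~\ref{lem:mix}(b) give
\[
\psi(\rho,R)=\frac{\Cov_\mu(a,b)}{\mu(a)\mu(b)}\le\frac{\mu\big((a^*-a)(b^*-b)\big)}{\mu(a)\mu(b)}\le C\psi(\rho,s)\psi(s',R).\qedhere
\]
\end{proof}

Call a sequence of scales $\rho\to\infty$ \emph{$A$-good} if, for every $t\ge1$,
\[
\limsup\frac{\pi(t\rho)}{\pi(\rho)}\le At^{-1/2},\qquad\limsup\frac{\pi(\rho)}{\pi(\rho/t)}\le At^{-1/2}.
\]
Statements about good scales are meant to hold far enough along the sequence, with constants depending on $A$. Since $\pi(2n)\ge c\pi(n)$, a fixed multiple of a good scale is good, with a different $A$. So we can fit any fixed number of thick annuli within a bounded ratio above or below $\rho$. Also, for fixed $\delta$, a box of size $\delta\rho$ on the boundary is connected to distance $\rho$ with probability $O(\delta^{1/2})$.

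The next proposition is the key step. It says that any influence is detected by a single crossing event, and also by a single pair of boundary spins.

\begin{proposition}\label{prop:detect}
Let $\rho$ be $A$-good. There are $\lambda>1$ and fixed multiples $s<s'$ and $x<y$ of $\rho$, all in $[2\rho,\lambda\rho/2]$, with the following property. For every $\varepsilon>0$ there is $C_\varepsilon$ such that every increasing function $g$ of $\Out(\lambda\rho)$ satisfies
\begin{equation}\label{eq:detect}
\osc_\rho(g)\le C_\varepsilon\Cov(h,g)+\varepsilon\osc_{\lambda\rho}(g)
\end{equation}
in both cases below, for all $0\le u\le\rho$.
\begin{enumerate}
\item[(i)] $G\in\mathcal G_r$ with $r\le\rho/C_\varepsilon$, and $h$ is the indicator that $\Lambda_s-(0,u)$ is connected to the complement of $\Lambda_{s'}-(0,u)$.
\item[(ii)] $G=\HH$ and $h=\pi(\rho)^{-2}\phi(x+u\lr y+u\mid\mathcal F)$, where $\mathcal F$ is generated by the edges of a fixed annulus separating these two points.
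\end{enumerate}
In both cases $h$ is increasing, bounded by a constant, and depends only on $\Out(\rho)\cap\In(\lambda\rho)$.

The same holds with inside and outside exchanged. Then $g$ depends on $\In(\rho/\lambda)$, the oscillations are $\osc^\rho$ and $\osc^{\rho/\lambda}$, the numbers $s,s',x,y$ lie in $[2\rho/\lambda,\rho/2]$, and $0\le u\le\rho/\lambda$.
\end{proposition}

\begin{proof}
Choose fixed multiples $\rho=\rho_0<\rho_1<\dots<\rho_7=\lambda\rho$ such that each $\Ann(4\rho_i,\rho_{i+1}/4)$ is thick and contains a corridor. We may assume that $\osc_{\lambda\rho}(g)=1$ and $\osc_\rho(g)>\varepsilon$. Since $\osc_\rho(g)\le1$, it suffices to prove $\Cov(h,g)\ge c(\varepsilon)$.

\emph{Step 1: closing a box lowers $g$.} We show that
\begin{equation}\label{eq:hole}
\phi(g)-\phi(g\mid\In(\rho_3)\text{ closed})\ge c_1=c_1(\varepsilon).
\end{equation}
The left side is $\phi(Z)$, where
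\[
Z=\phi(g\mid\omega|_{\In(\rho_3)})-\phi(g\mid\In(\rho_3)\text{ closed})\in[0,1].
\]
By the Markov property, $Z$ is an increasing function of the partition of the layer $B_{\rho_3}\setminus B_{\rho_3-\ell}$ into clusters of $\omega\cap\In(\rho_3)$. We have $\phi(Z\mid\In(\rho)\text{ open})>\varepsilon$. So by Lemma~\ref{lem:mix}(a), the function $Z_1(\omega)=Z(\omega\cup\In(\rho_1))$ has expectation at least $\varepsilon/2$.

Take the corridor between $\rho_1$ and $\rho_2$, raised by $r$ so that it lies in $G$. Let $Q^\pm$ be the translates of $B_{\delta\rho}$ centred under its feet, and assume $r\le\delta\rho/4$. Let $Z_2$ be $Z_1$ evaluated after closing all edges touching $Q^\pm$. Then $Z_2$ is increasing, and equals $Z_1$ unless $Q^+$ or $Q^-$ is connected to distance $\rho$. Fix $\delta$ so small that $\phi(Z_2)\ge\varepsilon/4$.

Let $E$ be the event that the concentric boxes of half the size are connected in the corridor. By FKG, $\phi(Z_21_E)\ge c(\varepsilon)$.

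Let $U_1,\dots,U_m$ be the clusters of $\omega\cap(\In(\rho_3)\setminus\In(\rho_2))$ that join $B_{\rho_2}$ to the layer. Each contains a different crossing cluster of a thick annulus. Revealing those clusters one at a time shows that $\phi(m>k)\le2^{-k}$. Fix $k=k(\varepsilon)$ such that $\phi(Z_21_E1_{m\le k})\ge c(\varepsilon)/2$.

Freeze the edges outside $\In(\rho_2)$, and suppose $m\le k$. Choose witnesses for $E$ and for the $m$ events that $U_i$ is connected to $B_{\rho_1}$ in $\In(\rho_3)$ avoiding $Q^\pm$. Any path realising one of the latter events meets any path realising $E$. Let $\Gamma$ consist of short paths joining a path in each successful witness to a path in the witness of $E$, if that one is successful. Then $|\Gamma|\le Ck$.

With probability at least $2^{-k-1}$, all the events that occur have successful witnesses. Suppose that this happens and that $E$ occurs. Then all vertices of the layer that are connected to $B_{\rho_1}$ avoiding $Q^\pm$ are connected to each other in $\omega\cup\Gamma$. Hence $Z(\omega\cup\Gamma)\ge Z_2(\omega)$. Lemma~\ref{lem:witness} now gives~\eqref{eq:hole}.

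\emph{Step 2: case \textup{(i)}.} Take $s=2\rho_3$ and $s'=\rho_4$. The event $\{h=0\}$ has probability at least $1/2$. On it, revealing the clusters of the inner square leaves a free measure on a subgraph of $G\setminus B_{\rho_3}$. So by~\eqref{eq:hole},
\[
\Cov(h,g)=\phi\big(1_{h=0}(\phi(g)-g)\big)\ge c_1/2 .
\]

\emph{Step 3: case \textup{(ii)}.} Let $\mathcal F$ be generated by $\Ann(\rho_4,\rho_5)$. Let $x$ and $y$ be the right feet of the corridors in $\Ann(\rho_3,\rho_4)$ and $\Ann(\rho_5,\rho_6)$, and translate both corridors by $u$. Removing two arms shows that $h\le C$.

Let $X$ be the event that $\Ann(\rho_3,\rho_6)$ is crossed. For a new parameter $\delta$, let $X_\delta$ be the event that it is crossed by a path avoiding the $\delta\rho$-neighbourhoods of the two left feet. Then $\phi(X\setminus X_\delta)=O(\delta^{1/2})$.

Freeze $\mathcal F$. Glue $X_\delta$ to the two events that, in a corridor, the right foot is connected to within $\delta\rho/2$ of the left foot. This gives
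\[
h\ge c_\delta\,\phi(X_\delta\mid\mathcal F).
\]
Let $0<v\le\delta c_\delta$, and consider the decreasing event $\mathcal L=\{h\le v\}$. By the last display, $\phi(\mathcal L\cap X)=O(\delta^{1/2})$. Also $\phi(\mathcal L)\ge1/2$, since $h=0$ when $\Ann(\rho_4,\rho_5)$ is not crossed.

On $X^c$, reveal the clusters of $B_{\rho_3}$, and apply FKG and~\eqref{eq:hole} to the remaining free measure. On $X$, use $\osc_{\lambda\rho}(g)=1$. For small $\delta$ we obtain
\[
\Cov(1_{h>v},g)=\phi\big(1_{\mathcal L}(\phi(g)-g)\big)\ge c_1\phi(\mathcal L\setminus X)-\phi(\mathcal L\cap X)\ge c_1/4 .
\]
For all other $v$ this covariance is nonnegative. Integrating over $v$ gives $\Cov(h,g)\ge\delta c_\delta c_1/4$.

The argument did not distinguish the two sides of an annulus. With decreasing radii $\rho_i$, and with $\In$ and $\Out$ exchanged, it proves the last statement.
\end{proof}

Put $\bar\psi=\sup_{G\in\mathcal G_r}\psi_G$. The next proof is the only place where Theorem~\ref{thm:adtw} enters the proof of Theorem~\ref{thm:main}.

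\begin{proposition}\label{prop:rec}
There are $\lambda_1$ and $\lambda_2>\lambda_1^2$, depending only on $A$ and $J$, with the following property. Let $r,\rho,R\to\infty$ with fixed ratios, where $\rho\ge2r$, $R\ge\lambda_2\rho$, and $\rho$ and $R$ are $A$-good. Then $\bar\psi(\rho,R)\le C$, and for every $\varepsilon>0$,
\[
\bar\psi(\rho,R)\le C_\varepsilon\Big(\frac\rho R\,\frac{\pi(R)^2}{\pi(\rho)^2}+\frac r\rho\Big)+\varepsilon\,\bar\psi(\lambda_1\rho,R/\lambda_1)+o(1).
\]
The constants do not depend on the ratios.
\end{proposition}

\begin{proof}
For large $\lambda_2$ the annulus is wide, so $\bar\psi\le C$. We may therefore assume that $r/\rho$ is small in terms of $\varepsilon$.

Apply Proposition~\ref{prop:detect} at $R$, inside out, to the function $f$ of~\eqref{eq:f}. Call the resulting detecting function $h'$. Since $\Cov(f,h')=\osc_\rho(h')$, we can then apply the proposition at $\rho$ to $g=h'$, with a smaller $\varepsilon$. In either case (i) or (ii), and for every $\varepsilon$, this gives
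\begin{equation}\label{eq:both}
\psi_G(\rho,R)\le C_\varepsilon\Cov_G(h,h')+\varepsilon\psi_G(\lambda\rho,R/\lambda).
\end{equation}

\emph{Reduction to $\HH$.} Use case (i), with the same $u$ at both ends. Let $F_u$ denote any of the three increasing functions $h$, $h'$, $hh'$. By monotonicity and translation,
\[
\phi_\HH(F_{u+r})\le\phi_G(F_u)\le\phi_\HH(F_u).
\]
Summing over $u=0,r,2r,\dots$, we find $u\le\rho$ for which the outer terms differ by $O(r/\rho)$ for all three functions. Since $\Cov_\HH(h,h')\le\psi_\HH(\lambda\rho,R/\lambda)$, we get
\begin{equation}\label{eq:toH}
\bar\psi(\rho,R)\le C_\varepsilon\big(\psi_\HH(\lambda\rho,R/\lambda)+r/\rho\big)+\varepsilon\bar\psi(\lambda\rho,R/\lambda).
\end{equation}

\emph{The minor.} Now use case (ii), with points $x<y$ at scale $\rho$ and points $a+u<b+u$ at scale $R$. Applying conditional FKG twice, and translating by $-u$, we have
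\begin{align*}
\pi(\rho)^2\pi(R)^2\Cov(h,h')&\le\Cov(1_{x\lr y},1_{a+u\lr b+u})\\
&\le\langle\sigma_{x-u}\sigma_{y-u}\sigma_a\sigma_b\rangle_\HH-K(y-x)K(b-a).
\end{align*}
By Theorem~\ref{thm:adtw}, up to an error $o(\pi(\rho)^2\pi(R)^2)$, the last expression is the minor
\[
K(b-x+u)K(b-y+u)\big(\theta(y-u)-\theta(x-u)\big),\qquad\theta(v)=\frac{K(a-v)}{K(b-v)}.
\]
By Proposition~\ref{prop:rsw}, the prefactor is $O(\pi(R)^4)$ and $\theta=O(1)$ at all these points. As $u$ runs over the multiples of $y-x$ in $[0,R/\lambda]$, the differences of $\theta$ telescope. So one of them is at most $C\rho/R$. With this $u$, \eqref{eq:both} becomes
\[
\psi_\HH(\rho,R)\le C_\varepsilon\frac\rho R\,\frac{\pi(R)^2}{\pi(\rho)^2}+\varepsilon\psi_\HH(\lambda\rho,R/\lambda)+o(1).
\]
Apply this to the good scales $\lambda\rho$ and $R/\lambda$, with a smaller $\varepsilon$, and substitute in~\eqref{eq:toH}. As $\HH\in\mathcal G_r$, the claim follows.
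\end{proof}

Displacing the boundary gives a bound in the other direction.

\begin{proposition}\label{prop:disp}
Let $R$ be $A$-good and a multiple of $r$, with $R\ge4r$. Then $\bar\psi(2r,R)\ge c(r/R)^2$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:rsw}, there is a fixed multiple $n$ of $R$ such that $K_n(2n)-K_{4R}(2n)\ge c\pi(R)^2$. So for some $L\in[4R,n-r]$,
\begin{equation}\label{eq:row}
K_{L+r}(2n)-K_L(2n)\ge c\,\pi(R)^2\,r/R .
\end{equation}
Let $a,b=(\mp n,L+r)$. Start from $\Sigma_L+(0,r)$ together with the vertical nearest-neighbour edges below it. Add the missing edges of $\Sigma_{L+r}$ in groups indexed by $u\in r\Z$, the group $u$ lying in $B_{2r}+u$. The left side of~\eqref{eq:row} is the sum of the resulting increments of $\co ab$.

Consider one step. Let $t$ be the spins on $(B_{R+\ell}\setminus B_R)+u$, and let $S$ be the event that $\sigma$ is constant on $B_{2r}+u$. Conditioning on $S$ multiplies the law of $t$ by $\mu(S\mid t)/\mu(S)$. As in Lemma~\ref{lem:submult}, this density is at most $1+\bar\psi(2r,R)$, both before and after the step. The two conditioned laws coincide. So the step changes the law of $t$ by at most $2\bar\psi(2r,R)$ in total variation. It does not change the function $t\mapsto\mu(\sigma_a\sigma_b\mid t)$.

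We claim that this function varies by at most $C\pi(R)^2e^{-c|u|/R}$. Given the spins farther than $R$ from $a$ and $b$, the expectation of $\sigma_a\sigma_b$ is at most $\pi(R)^2$ in absolute value. So it suffices to show that, for $|u|\ge4n$, the law of the spins above $[-2n,2n]$ depends on $t$ by at most $Ce^{-c|u|/R}$ in total variation.

Given $t$, the random-cluster measure outside $B_{R+\ell}+u$ is the measure with this box contracted, conditioned on a decreasing event. Couple the two measures monotonically while revealing the cluster of the box in the larger configuration. Beyond this cluster they agree. To reach abscissa $\pm2n$, the cluster must cross at least $c|u|/R-1$ disjoint thick annuli centred along the strip. This proves the claim.

Summing over $u$ bounds the left side of~\eqref{eq:row} by $C(R/r)\pi(R)^2\bar\psi(2r,R)$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

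\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Let $m<L\le2m$ and $n=Tm$, where $T$ is a large constant. In $\Sigma_L$, multiply the couplings of the edges touching the bottom row by $t\in[0,1]$. Let $a,b=(\mp n,L)$. As $t$ goes from $0$ to $1$, the correlation $\co ab_t$ increases from $K_{L-1}(2n)$ to $K_L(2n)$.

Put $F_a(u)=\co au_t$ and $F_b(u)=\co bu_t$. Every edge contributes nonnegatively to the derivative in $t$. Keeping only the nearest-neighbour edges of the bottom row and using~\eqref{eq:minor}, we get
\[
\frac d{dt}\co ab_t\ge c\sum_{u=-n}^{-1}F_b(u)F_b(u+1)\Big|\frac{F_a(u)}{F_b(u)}-\frac{F_a(u+1)}{F_b(u+1)}\Big| .
\]

Let $t\ge1/2$. Apply Lemma~\ref{lem:corridor}(a) to the strip without its bottom row, and add one vertical edge. This gives $F_b(u)\ge c_T\pi(m)^2$ for $|u|\le n$, and $F_a(-n)\ge c\pi(m)^2$ with $c$ independent of $T$. On the other hand, by~\eqref{eq:inter} and Proposition~\ref{prop:rsw},
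\[
F_b(-n)\le CK_L(2n)\le C\pi(m)^2/T.
\]
For large $T$ the ratio $F_a/F_b$ is thus at least $2$ at $-n$. By symmetry it equals $1$ at $0$. So the derivative is at least $c\pi(m)^4$.

Integrating over $t$ and summing over $L$ gives $cm\pi(m)^4\le K(2n)\le C\pi(m)^2$. Hence $K(m)\le C\pi(m)^2\le C/m$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Suppose that it fails. We first select scales around which $\pi^2$ decays faster than $1/n$ in a regular way. Put
\[
\xi_j=\log_2\frac{\pi(2^j)^2}{\pi(2^{j+1})^2}\in[0,C].
\]
Along a subsequence, the averages of $\xi_1,\dots,\xi_N$ converge to a number larger than one. The empirical measures of the shifts of $(\xi_j)$ then have a shift-invariant limit point on $[0,C]^\Z$ with this mean. It has an ergodic component with mean $\alpha>1$.

Let $\zeta$ be a typical point of this component. Then $\zeta_i=\lim_k\xi_{j_k+i}$ for all $i$, for some sequence $j_k\to\infty$. Let $r$ run along $2^{j_k}$. By the ergodic theorem, uniformly in $0\le i\le j$,
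\begin{equation}\label{eq:slope}
\lim_k\frac{\pi(2^jr)^2}{\pi(2^ir)^2}=2^{-\alpha(j-i)+o(j)}\qquad\text{as }j\to\infty.
\end{equation}

Call an index $i$ good if, for all $d\ge1$, both $\zeta_i+\dots+\zeta_{i+d-1}$ and $\zeta_{i-d}+\dots+\zeta_{i-1}$ are at least $d-A_0$. Since $\alpha>1$, this has positive probability for large $A_0$. Hence the $m$th positive good index is $\nu m+o(m)$, for some finite $\nu$. There is a single $A$ such that $2^ir$ is $A$-good for every good index $i$.

Put $\gamma=1+\alpha$ and $\Psi(i,j)=\limsup_k\bar\psi(2^ir,2^jr)$. By Proposition~\ref{prop:rec} and~\eqref{eq:slope}, there are integers $d$ and $d'$ such that, for good $i\ge1$ and good $j\ge i+d'$, we have $\Psi(i,j)\le C$ and
\begin{equation}\label{eq:iter}
\Psi(i,j)\le C_\varepsilon\big(2^{-\gamma(j-i)+o(j)}+2^{-i}\big)+\varepsilon\Psi(i+d,j-d).
\end{equation}

Take $\varepsilon=2^{-2\gamma\nu d-1}$ and iterate. At each step move both arguments inward by $d$ good indices, as the monotonicity of $\Psi$ allows. After $m$ steps each argument has moved by $\nu dm+o(j)$. Stop at the last pair whose difference is at least $d'$. This happens after $(j-i)/(2\nu d)+o(j)$ steps, and at that pair $\Psi\le C$. The resulting series is geometric, and we obtain
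\begin{equation}\label{eq:window}
\Psi(i,j)\le2^{o(j)}\big(2^{-\gamma(j-i)}+2^{-i}\big).
\end{equation}

Now choose good indices $i_1<j_1<i_2<j_2<\cdots$ as follows, with $i_1$ large. Let $j_m$ be the first good index above $(1+1/\gamma)i_m$. Let $i_{m+1}$ be the first good index above $j_m+d''$, where the constant $d''$ makes the annulus in between wide enough for Lemma~\ref{lem:submult}. Then $i_{m+1}=j_m+o(j_m)$, and~\eqref{eq:window} gives
\[
\Psi(i_m,j_m)\le2^{-\gamma(j_m-i_m)+o(j_m)}.
\]
The $j_m$ grow geometrically, so the error terms add up to $o(j_m)$. By Lemma~\ref{lem:submult},
\[
\Psi(1,j_m)\le C^m\prod_{l\le m}\Psi(i_l,j_l)\le2^{-\gamma j_m+o(j_m)}.
\]
But Proposition~\ref{prop:disp} gives $\Psi(1,j_m)\ge c\,2^{-2j_m}$. Therefore $\gamma\le2$, which contradicts $\alpha>1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arm}]
Combine Proposition~\ref{prop:rsw} with Theorem~\ref{thm:main}.
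\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
By the Griffiths inequality, $S_n$ is at least a product of $k$ two-point functions and at most $\pi(cn)^{2k}$. This gives the first claim.

If the ratios converge, their limits are positive and finite by Proposition~\ref{prop:rsw}. Then $K$ is regularly varying. So the limit is $t^{-a}$, where $-a=\lim\log K(n)/\log n$; see~\cite[Chapter~1]{BGT}. Theorem~\ref{thm:main} gives $a=1$, and Theorem~\ref{thm:adtw} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aiz} M. Aizenman, \emph{Geometric analysis of $\varphi^4$ fields and Ising models}, Comm. Math. Phys. 86 (1982).
\bibitem{ADS} M. Aizenman, H. Duminil-Copin and V. Sidoravicius, \emph{Random currents and continuity of Ising model's spontaneous magnetization}, Comm. Math. Phys. 334 (2015).
\bibitem{ADTW} M. Aizenman, H. Duminil-Copin, V. Tassion and S. Warzel, \emph{Emergent planarity in two-dimensional Ising models with finite-range interactions}, Invent. Math. 216 (2019).
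\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular Variation}, Cambridge University Press, 1987.
\bibitem{BC} T. W. Burkhardt and J. L. Cardy, \emph{Surface critical behaviour and local operators with boundary-induced critical profiles}, J. Phys. A 20 (1987).
\bibitem{CGG} G. Cava, A. Giuliani and R. L. Greenblatt, \emph{The scaling limit of boundary spin correlations in non-integrable Ising models}, J. Math. Phys. 66 (2025).
\bibitem{DHN} H. Duminil-Copin, C. Hongler and P. Nolin, \emph{Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model}, Comm. Pure Appl. Math. 64 (2011).
\bibitem{DM} H. Duminil-Copin and I. Manolescu, \emph{Planar random-cluster model: scaling relations}, Forum Math. Pi 10 (2022).
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion, \emph{Absence of infinite cluster for critical Bernoulli percolation on slabs}, Comm. Pure Appl. Math. 69 (2016).
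\bibitem{DT} H. Duminil-Copin and V. Tassion, \emph{Renormalization of crossing probabilities in the planar random-cluster model}, Mosc. Math. J. 20 (2020).
\bibitem{GP} P. Galashin and P. Pylyavskyy, \emph{Ising model and the positive orthogonal Grassmannian}, Duke Math. J. 169 (2020).
\bibitem{Gin} J. Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970).
\bibitem{GGM} A. Giuliani, R. L. Greenblatt and V. Mastropietro, \emph{The scaling limit of the energy correlations in non-integrable Ising models}, J. Math. Phys. 53 (2012).
\bibitem{GHS} R. B. Griffiths, C. A. Hurst and S. Sherman, \emph{Concavity of magnetization of an Ising ferromagnet in a positive external field}, J. Math. Phys. 11 (1970).
\bibitem{Gri} G. Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.
\bibitem{GJ} G. Grimmett and S. Janson, \emph{Random even graphs}, Electron. J. Combin. 16 (2009).
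\bibitem{GBK} J. Groeneveld, R. J. Boel and P. W. Kasteleyn, \emph{Correlation-function identities for general planar Ising systems}, Physica A 93 (1978).
\bibitem{Lis} M. Lis, \emph{The planar Ising model and total positivity}, J. Stat. Phys. 166 (2017).
\bibitem{MW} B. M. McCoy and T. T. Wu, \emph{The Two-Dimensional Ising Model}, Harvard University Press, 1973.
\bibitem{NTW} C. M. Newman, V. Tassion and W. Wu, \emph{Critical percolation and the minimal spanning tree in slabs}, Comm. Pure Appl. Math. 70 (2017).
\bibitem{OAI} OpenAI, \emph{Conformal universality of bulk Ising correlations under weak interactions}, preprint, github.com/openai/math (2026).
\end{thebibliography}

\end{document}
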